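\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\renewcommand{\P}{\mathcal{P}}
\DeclareMathOperator{\ex}{ex}
\newcommand{\claim}[2]{\begin{equation}\label{#1}\begin{minipage}[c]{0.8\textwidth}\em #2\end{minipage}\end{equation}}

\title{On the number of edges in large highly connected\\ graphs with no $K_t$ minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mader proved that, for $t\le 7$, a graph on $n\ge t$ vertices with no $K_t$ minor has at most $(t-2)n-\binom{t-1}{2}$ edges. For large $t$ this fails by a factor of order $\sqrt{\log t}$. Seymour and Thomas conjectured that the bound holds for every~$t$ if the graph is large and $(t-2)$-connected.

We prove Mader's bound for every $t$ and all sufficiently large $(t-1)$-connected graphs. The bound is exact for these graphs. Our hypothesis exceeds the conjectured connectivity by one.
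\end{abstract}

\section{Introduction}

All graphs considered here are finite and simple; parallel edges created by a contraction are suppressed. Terms that we do not define are used as in~\cite{diestel}.

The structure theorem of Robertson and Seymour~\cite{GM16} describes the graphs with no $K_t$ minor up to pieces of bounded size and vortices of bounded depth. The work of Diestel, Kawarabayashi, M\"uller and Wollan~\cite{DKMW} refined it with applications to large, highly connected graphs in mind. For such graphs one expects that the approximate description can be turned into exact statements. The most basic of these concerns the number of edges.

Mader~\cite{Mader} showed that for $t\le 7$ a graph on $n\ge t$ vertices with no $K_t$ minor has at most
\begin{equation}\label{mader}
(t-2)n-\binom{t-1}{2}
\end{equation}
edges. For $t=8$ and $t=9$ there are exceptions, which were determined by J\o rgensen~\cite{Jorgensen} and by Song and Thomas~\cite{SongThomas}. For large $t$, the maximum number of edges is of order $t\sqrt{\log t}\cdot n$, by the results of Kostochka~\cite{Kostochka} and Thomason~\cite{Thomason}. However, the known large examples that violate~(\ref{mader}) consist of small graphs pasted together along small separators. Seymour and Thomas (see~\cite{SongThomas}) conjectured that, for every~$t$, the bound~(\ref{mader}) holds for all sufficiently large $(t-2)$-connected graphs with no $K_t$ minor. The results just cited confirm this for $t\le 9$.

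Much less has been proved for general~$t$. B\"ohme, Kawarabayashi, Maharry and Mohar~\cite{BKMM} (see also~\cite{FM}) found a $K_t$ minor in every large $(3t-1)$-connected graph of minimum degree at least $31t/2$. Norin and Thomas announced that every large $t$-connected graph with no $K_t$ minor becomes planar after the deletion of $t-5$ vertices, which implies~(\ref{mader}) for $t$-connected graphs. Proofs of this have appeared for $t=6$, by Kawarabayashi, Norin, Thomas and Wollan~\cite{KNTW1,KNTW2}, and for $t=7$, by Erginsoy~\cite{Erginsoy}. We know of no earlier published proof of~(\ref{mader}) for all~$t$ under any connectivity hypothesis for which the bound is attained.

We prove~(\ref{mader}) for every $t$ and all sufficiently large $(t-1)$-connected graphs. This is one step beyond the range of the announced theorem, and one step short of the conjecture, which we do not prove.

The usual way to prove a bound like~(\ref{mader}) is to contract edges that lie in few triangles. The difficulty is that this destroys connectivity. We get around it in two ways. First, we count edges only inside a set $X$ of vertices, and let the other vertices serve only to connect~$X$. Second, in the main case of the proof we count without contracting. There the graph contains a long strip traversed by disjoint paths. We sort these paths into classes according to how they can be permuted, and push each class into an extreme position. After that, the vertices off the paths can be removed in groups that are planar enough for Euler's formula to apply.

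Long strips with homogeneous parts go back to Oporowski, Oxley and Thomas~\cite{OOT}, and were developed in~\cite{BKMM,KNTW1,FKMPW}. We borrow that framework, and also the idea of moving tokens between the paths. Other debts are noted where they occur.

The plan of the paper is this. Section~\ref{sec:thms} fixes terminology and states the main theorem and the two results it rests on. Section~\ref{sec:rooted} contains lemmas on rooted minors. In Section~\ref{sec:wheel} we use them to prove the exact bound for graphs containing a certain wheel. Section~\ref{sec:paths} collects lemmas on rerouting paths. We find the strip in Section~\ref{sec:strip}, build complete minors in it in Section~\ref{sec:routing}, and count its edges in Section~\ref{sec:count}. Section~\ref{sec:main} puts these steps together. The last section explains what is missing for connectivity $t-2$.

\section{Edge Bounds and Structure Theorems}
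\label{sec:thms}

A set $D$ of vertices is \emph{connected} if it is non-empty and induces a connected graph. We write $N(D)$ for the set of its neighbours outside~$D$. Two disjoint sets are \emph{adjacent} if an edge joins them. To \emph{complete} a set is to add all missing edges inside it.

Walls, with their rows, columns, bricks and boundary cycles, are as in~\cite{DKMW}. A \emph{subwall} is formed by consecutive rows and columns. A wall $W$ in a surface is \emph{flat} if its boundary cycle bounds an open disc $D(W)$ in which the bricks bound disjoint discs. We need the following part of Theorem~2 of~\cite{DKMW}.

\begin{thm}\label{thm:DKMW}
For every $t\ge5$ there is an $\alpha$ such that for every $r\ge3$ there is a $w$ with the following property. Let $G$ have tree-width at least $w$ and no $K_t$ minor. Then there is a set $A$ of at most $\alpha$ vertices such that $G-A$ is an edge-disjoint union of graphs $G_0,\dots,G_n$, with $G_i\cap G_j\subseteq G_0$ for $i\ne j$. The \emph{vortices} $G_1,\dots,G_n$, with their \emph{societies} $\Omega_i=V(G_i\cap G_0)$, are divided into \emph{large} and \emph{small} ones so that the following holds.
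\begin{enumerate}[\rm(i)]
\item If $G_i$ is small then $|\Omega_i|\le3$, and any one or two pairs of vertices of $\Omega_i$ can be linked in $G_i$ by internally disjoint paths with no inner vertex in~$\Omega_i$.
\item The graph $G_0'$ obtained from $G_0$ by completing the societies of the small vortices is embedded in a surface. It contains a flat $r$-wall whose closed disc avoids the societies of the large vortices.
\end{enumerate}
\end{thm}

We also use the two paths theorem of Seymour~\cite{Seymour} and Thomassen~\cite{Thomassen}. The following form results because a vertex with four paths to the terminals is not removed by reductions along separators of size at most three.

\begin{thm}\label{thm:two}
Let $b_1,b_2,b_3,b_4$ be distinct vertices of a graph $G$ that has no $b_1$--$b_4$ path disjoint from a $b_2$--$b_3$ path. Let $C$ be a set of other vertices, each linked to $b_1,\dots,b_4$ by four paths that meet only in that vertex. Then the union of $G[C\cup\{b_1,\dots,b_4\}]$ and the cycle $b_1b_2b_4b_3b_1$ is planar.
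\end{thm}

Our main result is the following.

\begin{thm}\label{thm:main}
For every $t\ge2$ there is an integer $N$ such that every $(t-1)$-connected graph with $n\ge N$ vertices and more than $(t-2)n-\binom{t-1}2$ edges has a $K_t$ minor.
\end{thm}

For $t\ge5$, the join of $K_{t-5}$ with a 4-connected plane triangulation is $(t-1)$-connected, has no $K_t$ minor, and has exactly $(t-2)n-\binom{t-1}2$ edges. So the bound is exact.

By Mader's theorem we may assume that $t\ge8$. From now on we fix $p:=t-2$. For a set $X$ of vertices of $G$, and any set $D$ of vertices, put
\[
\ex(X):=|E(G[X])|-p|X|,\qquad f_X(D):=\ex(X)-\ex(X\setminus D).
\]
Thus $f_X(D)$ is the number of edges of $G[X]$ with an end in $D$, minus $p|X\cap D|$. We call $X$ \emph{heavy} if $|X|\ge p$ and $\ex(X)>-\binom{p+1}2$. We call $X$ \emph{inseparable} if for every set $S$ of at most $p$ vertices, $X\setminus S$ lies in one component of $G-S$. The vertex set of a graph as in Theorem~\ref{thm:main} is heavy and inseparable, so it suffices to prove the following stronger statement.

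\begin{thm}\label{thm:sets}
Every graph with a sufficiently large heavy inseparable set of vertices has a $K_{p+2}$ minor.
\end{thm}

A heavy set has at least $p+2$ vertices. Hence, in a minimal heavy set $X$, every vertex has at least $p+1$ neighbours in~$X$. For an edge $uv$, let $X/uv$ be the image of $X$ in $G/uv$. Call $uv$ \emph{firm} if $u$ and $v$ lie in $X$ and have at least $p$ common neighbours in~$X$. If $X$ is heavy and $uv$ is not firm, then $X/uv$ is heavy.

\section{Finding Rooted Minors}
\label{sec:rooted}

Let $T$ be a set of $p$ vertices. A \emph{$T$-clique} consists of $p$ disjoint, pairwise adjacent connected sets, each containing a vertex of~$T$. A \emph{$T$-book} consists of disjoint connected sets $U$, $V$ and $B_x$ ($x\in T$), with $x\in B_x$, such that $U$ and $V$ are adjacent to each other and to every~$B_x$. A $T$-book needs no edge inside~$T$. A $T$-clique and a $T$-book that meet only in $T$ form a $K_{p+2}$ minor.

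\begin{lem}\label{lem:piece}
Let $X$ be a minimal heavy set, and let $D$ be a connected set that meets $X$ and has exactly $p$ neighbours. Then $X':=X\cap(D\cup N(D))$ is heavy once $N(D)$ is completed.
\end{lem}

\begin{proof}
We may assume that $X'\ne X$. As $G[X]$ has minimum degree greater than~$p$, both $X'$ and $X\setminus D$ have more than $p$ vertices. So $f_X(D)>0$, by minimality. With $j:=|X\cap N(D)|$, after the completion we have $\ex(X')=f_X(D)+\binom j2-pj>-\binom{p+1}2$.
\end{proof}

\begin{lem}\label{lem:firm}
Let $D$ be a connected set with $|N(D)|=p+1$, and let $uv$ be a firm edge with $u\in N(D)$ and $v\in D$. Assume that no connected proper subset $D'$ of $D$ that meets $X$ satisfies $u\in N(D')$ and $|N(D')|\le p+1$. Then $G[D\cup N(D)]$ has a $T$-book for $T=N(D)\setminus\{u\}$.
\end{lem}

\begin{proof}
It suffices to find $p$ disjoint paths in $G[D\cup T]-v$ from $T$ to common neighbours of $u$ and $v$ in~$X$. If these do not exist, a set $S$ of fewer than $p$ vertices meets all such paths. Some common neighbour in $X$ avoids $S$, and it must lie in~$D$. Its component in $G[D]-S-v$ has all its neighbours in $S\cup\{u,v\}$, contrary to our assumption.
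\end{proof}

The next lemma is a variant of Wollan's theorem~\cite{Wollan} on rooted $K_{2,p}$ minors. We need the two unrooted branch sets to be adjacent, and we count edges only in~$X$.

\begin{lem}\label{lem:book}
Let $T$ be a set of $p$ vertices of $G$, and let $X$ be heavy once $T$ is completed. Assume that every connected set that avoids $T$ and meets $X$ has at least $p$ neighbours. Then $G$ has a $T$-book.
\end{lem}

\begin{proof}
Take a counterexample with $|G|+|X|$ minimum. We may assume that $T$ is complete. Then $X$ is a minimal heavy set.
\claim{c:book}{If a connected set $D$ avoids $T$, meets $X$ and has exactly $p$ neighbours, then $N(D)=T$.}
Otherwise $G[D\cup N(D)]$ is smaller than~$G$, so it has an $N(D)$-book by Lemma~\ref{lem:piece} and minimality. By our assumption and Menger's theorem, $G-D$ has $p$ disjoint $N(D)$--$T$ paths. These extend it to a $T$-book. This proves~(\ref{c:book}).

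By~(\ref{c:book}), contracting an edge with an end outside $T$ preserves the assumption about neighbours. So all these edges are firm.

Choose a minimal connected set $D$ avoiding $T$ with $|N(D)|\le p+1$ and $N(D)\not\subseteq T$. Such a set exists: any $x\in X\setminus T$ has a neighbour outside~$T$, whose component in $G-T-x$ qualifies. Pick an edge $uv$ with $u\in N(D)\setminus T$ and $v\in D$. It is firm, so $D$ meets $X$, and $|N(D)|=p+1$ by~(\ref{c:book}). Lemma~\ref{lem:firm} gives a $T'$-book in $G[D\cup N(D)]$, where $T'=N(D)\setminus\{u\}$. If a set $S$ of fewer than $p$ vertices separated $T'$ from $T$ in $G-D-u$, then the component of $G-S-u$ containing $D$ would contradict~(\ref{c:book}) or our assumption. So the $T'$-book extends to a $T$-book.
\end{proof}

Put $m:=p+p^{p+1}$. The \emph{rack} is the graph obtained from a path on $m$ vertices, its \emph{rim}, by adding $p-1$ independent vertices, its \emph{hubs}, each adjacent to the whole rim. The rack is $p$-connected. The branch sets of a rack minor are called \emph{rim sets} and \emph{hub sets}.

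A \emph{$T$-rack} is a family of disjoint non-empty branch sets, one for each vertex of the rack, with the following two properties. Every branch set is either connected and disjoint from $T$, or has a vertex of $T$ in each of its components. Branch sets of adjacent vertices are adjacent unless both meet~$T$. Every rack minor is a $T$-rack. It remains one if we delete a component of $G-T$ that contains no branch set.

The induction in the next proof is that of Robertson and Seymour~\cite[Section~5]{GM13} for complete minors.

\begin{lem}\label{lem:rack}
Let $G$ have a $T$-rack, where $|T|=p$. Assume that every connected set that avoids $T$ and contains a branch set has at least $p$ neighbours. Then $G$ has a $T$-clique.
\end{lem}

\begin{proof}
We apply induction on~$|G|$. Suppose first that a branch set contains an edge $uv$ with an end outside~$T$. We may assume that contracting $uv$ violates the assumption. Then there is a connected set $D$ that avoids $T$ and contains a branch set, with $|N(D)|=p$ and $u,v\in N(D)$. Now $N(D)$ meets fewer than $p$ branch sets. As the rack is $p$-connected, all the others lie in~$D$. So the traces of the branch sets form an $N(D)$-rack in $G[D\cup N(D)]$. This graph is smaller than $G$, because $N(D)\neq T$, and thus has an $N(D)$-clique. By Menger's theorem, this extends to a $T$-clique.

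We may therefore assume that every branch set is a single vertex or a subset of~$T$. At least $p^{p+1}$ rim vertices lie outside $T$, and each has a neighbour in every hub set. Hence some set $R$ of $p^2$ of them has a set $Z$ of $p-1$ common neighbours in the hub sets. By our assumption there are $p$ disjoint $T$--$(R\cup Z)$ paths. Of those ending in $R$, extend all but one by an edge to the unused vertices of~$Z$. The remaining path is adjacent to all the others. Unused vertices of $R$ make the others pairwise adjacent.
\end{proof}

\section{Contracting a Wheel}
\label{sec:wheel}

A \emph{wheel} in $G$ consists of two rack minors $F_1,F_2$ with the following properties.
\begin{itemize}
\item The last rim set of each is adjacent to the first rim set of the other.
\item For every $j$, the $j$th hub sets of $F_1$ and $F_2$ are either adjacent, or equal to the same single vertex, which we call a \emph{shared} hub.
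\item Apart from the shared hubs, all branch sets are disjoint.
\end{itemize}

If a set $S$ meets at most $p$ branch sets, then all the other branch sets lie in one component of $G-S$. Indeed, either $S$ avoids both $j$th hub sets for some~$j$, or it meets at most one rim set. We call this component the \emph{main} component. A set $X$ \emph{leans on} the wheel if $X\setminus S$ lies in the main component of $G-S$ whenever $|S|<p$.

\begin{lem}\label{lem:wheel}
If a heavy set $X$ leans on a wheel in $G$, then $G$ has a $K_{p+2}$ minor.
\end{lem}

\begin{proof}
Take a counterexample with $|G|+|X|$ minimum. Then $X$ is a minimal heavy set. We first show the following.
\claim{c:lean}{If $|S|\le p$, then $X\setminus S$ lies in the main component of $G-S$.}
Suppose that another component $D$ meets~$X$. It contains no branch set. So each of its connected subsets that meets $X$ has at least $p$ neighbours; in particular, $N(D)=S$ and $|S|=p$. By Lemmas~\ref{lem:piece} and~\ref{lem:book}, the graph $G[D\cup S]$ has an $S$-book. In $G-D$, the minor $F_1$ induces an $S$-rack. Suppose a connected set $D'$ avoids $D\cup S$, contains a branch set, and has fewer than $p$ neighbours. Then $D'$ is the main component of $G-N(D')$, but misses $X\cap D$, which is impossible. So $G-D$ has an $S$-clique by Lemma~\ref{lem:rack}, and $G$ has a $K_{p+2}$ minor. This proves~(\ref{c:lean}).

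If we contract an edge that does not join two different branch sets, the wheel survives, and by~(\ref{c:lean}) the image of $X$ leans on it. Hence all such edges are firm.
\claim{c:single}{All branch sets of $F_2$ are single vertices.}
Suppose one of them contains an edge $uv$, and let $T$ be a set of $p$ common neighbours of $u$ and $v$ in~$X$. The graph $G-u-v$ contains $F_1$ but has no $T$-clique. By Lemma~\ref{lem:rack} there is a set $S\supseteq\{u,v\}$ with $|S|\le p+1$ such that some component of $G-S$ contains a branch set and avoids~$T$. As $S$ meets at most $p$ branch sets, this is the main component. So another component $D_0$ of $G-S$ meets $T\subseteq X$, and $D_0$ contains no branch set.

Choose a minimal connected set $D\subseteq D_0$ that meets $X$ and has at most $p+1$ neighbours. By~(\ref{c:lean}) it has exactly $p+1$. There is a firm edge $u'v'$ with $v'\in D$ such that $u'\in N(D)$ is not a shared hub. Indeed, if a branch set meets $D$ we can take an edge inside that branch set; otherwise all edges at $D$ are firm. Put $T':=N(D)\setminus\{u'\}$. By Lemma~\ref{lem:firm}, $G[D\cup N(D)]$ has a $T'$-book.

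One of $F_1,F_2$ avoids $u'$ and induces a $T'$-rack in $G-D-u'$. A set violating the assumption of Lemma~\ref{lem:rack} in this graph would have at most $p$ neighbours in~$G$, would contain a branch set, and would avoid $D\cup N(D)$. This contradicts~(\ref{c:lean}). So $G-D-u'$ has a $T'$-clique, and $G$ has a $K_{p+2}$ minor. This proves~(\ref{c:single}).

Let $r_1\dots r_m$ be the rim of $F_2$, and $Z$ its set of hubs. Put $c:=\binom{p-1}2$, and call $r_i$ \emph{central} if $c<i\le m-c$. The graph $G-Z$ cannot contain three disjoint, pairwise adjacent connected sets that are adjacent to every vertex of $Z$ and together avoid $c$ rim vertices. For those $c$ vertices could be used to make $Z$ complete, yielding a $K_{p+2}$ minor. Hence the rim has no chord at a central vertex. Moreover, let $C$ be a component of $G-V(F_2)$ adjacent to a central vertex. Then $C$ has at most two neighbours on the rim. If it has two, they are consecutive, and $C$ is not adjacent to all of~$Z$. So $|N(C)|\le p$, and $C$ avoids $X$ by~(\ref{c:lean}).

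Let $T:=Z\cup\{r_{c+1}\}$. Put $R:=\emptyset$ if $Z$ is complete, and $R:=\{r_{c+2},\dots,r_{2c+1}\}$ otherwise. Then $G[T\cup R]$ has a $T$-clique. We finish by applying Lemma~\ref{lem:book} to $G-R$ and $X\setminus R$.

Suppose $X$ meets~$R$. A central vertex in $X$ has at least $p+1$ neighbours in~$X$, so $X$ contains $Z$ and $r_{c+1},\dots,r_{2c+2}$. Thus $f_X(R)=1$, while completing $T$ adds an edge inside~$X$. So in all cases $X\setminus R$ is heavy once $T$ is completed.

Finally, suppose that a connected set $D$ in $G-R-T$ meets $X$ and has fewer than $p$ neighbours in $G-R$. Since the components $C$ above avoid $X$, the only possible neighbour of $D$ in $R$ is $r_{2c+1}$. By~(\ref{c:lean}), then, $D$ is the main component of $G-N(D)$, so $V(F_2)\subseteq D\cup N(D)$. Hence all $p$ vertices of $T$ are neighbours of~$D$, a contradiction. So $G-R$ has a $T$-book.
\end{proof}

\section{Rerouting Path Systems}
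\label{sec:paths}

In this section we fix a graph and two disjoint sets $L,R$ of $k$ vertices each. A \emph{linkage} is a set of $k$ disjoint $L$--$R$ paths. These are its \emph{tracks}, and they are ordered from $L$ to~$R$. A \emph{bridge} is a component left after deleting the tracks. Two tracks are \emph{joined} if some path between them has no inner vertex on a track. They are \emph{crossed} if there are two disjoint such paths whose ends appear on the two tracks in opposite orders. Crossed tracks can be rerouted so as to exchange their last vertices. Our first lemma is a converse.

\begin{lem}\label{lem:cross}
If $k=2$ and there are two linkages that pair $L$ with $R$ differently, then the tracks of some linkage are crossed.
\end{lem}

\begin{proof}
Choose two such linkages $\{a,g\}$ and $\{a',g'\}$, where $a$ and $a'$ have the same first vertex, with as few edges as possible in their union. Let $a'$ first leave $a$ at~$x$, and next meet $a\cup g$ at~$u$. If $u\in a$, replacing $xau$ by $xa'u$ removes an edge from the union. So $u\in g$. Similarly, $g'$ first leaves $g$ at a vertex $x'$, and next meets $a\cup g$ at a vertex $u'\in a$. As $a'$ and $g'$ are disjoint, $u$ comes after $x'$, and $u'$ comes after~$x$.
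\end{proof}

\begin{lem}\label{lem:onepass}
Let $D$ be a connected set that is met by some linkage and avoided by another. Then there is a linkage of which exactly one track meets~$D$, and does so in a subpath.
\end{lem}

\begin{proof}
Contract $D$ to a vertex~$d$. We view linkages as flows in the usual digraph, in which every vertex is replaced by an arc. A linkage meeting $D$ gives a flow $\varphi$ consisting of $k$ paths that are disjoint except at~$d$. The support of $\varphi$ has no directed cycle through~$d$. Let $\psi$ be a linkage avoiding $d$ with as few arcs as possible outside this support.

The circulation $\varphi-\psi$ is a sum of unit circulations along cycles, all agreeing with it in sign. Let $\chi$ be one that passes through~$d$. It is negative on some arc. So $\psi+\chi$ is a $0/1$-valued flow with fewer arcs outside the support of $\varphi$ than $\psi$ has. The linkage contained in this flow must therefore use~$d$. Expand $d$ to a path in~$D$.
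\end{proof}

\begin{lem}\label{lem:two}
Let $\P$ be a linkage, and let $N$ be a set of vertices each of which lies on some linkage. Assume that there are no $|N|$ disjoint $N$--$V(\P)$ paths. Then there is a linkage $\P'$ with two disjoint $N$--$V(\P')$ paths ending on the same track, of which the one with the earlier end starts outside $V(\P)$.
\end{lem}

\begin{proof}
We may take $N$ to be minimal. By Menger's theorem, a set $S$ of $|N|-1$ vertices separates $N$ from $V(\P)$. Let $D$ be the union of the components left after deleting $S$ that meet~$N$. Then $D$ avoids $V(\P)$, and in particular $L\cup R$. For every $u\in N$ there are disjoint paths from $N\setminus\{u\}$ onto $S$ that lie in $D$ except for their last vertices.

Let $\P'$ be a linkage through a vertex of $N\setminus S$. Call a maximal subpath of a track of $\P'$ inside $D\cup S$ a \emph{segment} if it meets~$D$. There are $j\ge1$ segments, and they have $2j$ distinct ends, all in~$S$. Let $u$ be the first vertex of a segment if some such vertex lies in~$N$, and arbitrary otherwise. Take the $2j$ paths from $N\setminus\{u\}$ to the ends of the segments, and stop each at its first vertex on~$\P'$. That vertex lies on a segment.

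At most $j-1$ of these paths consist of just the first vertex of a segment. Among the others, two end on the same segment. Suppose the one with the earlier end starts on~$\P$. Then it starts in~$S$, so it is trivial and consists of an end of that segment. But it can be neither the first end nor the last.
\end{proof}

\section{Finding a Strip}
\label{sec:strip}

Call $(G,X)$ a \emph{candidate} if $G$ has no $K_{p+2}$ minor and $X$ is heavy and inseparable. Given $n_0\ge p$, a candidate with $|X|\ge n_0$ is \emph{$n_0$-optimal} if
\begin{itemize}
\item no candidate $(G',X')$ with $n_0\le|X'|\le|X|$ has $\ex(X')>\ex(X)$, and
\item no candidate $(G',X')$ with $|X'|=|X|$ and $\ex(X')=\ex(X)$ has $|G'|<|G|$.
\end{itemize}
For such a candidate the following holds.
\claim{c:opt}{We have $f_X(D)\ge0$ whenever $|X\setminus D|\ge n_0$. If an edge has an end outside $X$, then both its ends lie in a set $S$ of $p+1$ vertices such that $X$ meets two components of $G-S$.}
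For otherwise we could remove $D$ from $X$, or contract that edge.

\begin{lem}\label{lem:tw}
The tree-width of an $n_0$-optimal candidate is bounded in terms of $p$ and~$n_0$.
\end{lem}

\begin{proof}
Suppose not. Let $\alpha$ be as in Theorem~\ref{thm:DKMW}. Choose integers $s_0<\dots<s_{\alpha+1}$, each large compared with $p$, $n_0$ and its predecessor, and apply that theorem with $r=s_{\alpha+1}$. A wall has no triangle. So by~(i) we can replace the edges of our wall that are not in $G_0$ by internally disjoint paths through small vortices, obtaining a wall in $G-A$.

For a subwall $W$, let $C(W)$ be the cycle of $G-A$ corresponding to its boundary cycle. Let $I(W)$ be the union of the components of $G-A-C(W)$ that have a vertex in $D(W)$ and a neighbour on $C(W)$. Put $K(W):=I(W)\cup C(W)$, which is connected. As small societies are complete in $G_0'$, every vertex of $I(W)$ lies in $D(W)$ or in a small vortex whose society meets $D(W)$. Hence $K(W')\subseteq I(W)$ if $\overline{D(W')}\subseteq D(W)$, and then we say that $W'$ is \emph{inside}~$W$. Likewise, $K(W)$ and $K(W')$ are disjoint if the two closed discs are.

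Let $Z(W)$ be the set of vertices of $A$ with a neighbour in $I(W)$. Start with the whole wall. As long as the current wall $W$, of size~$s_j$, has a subwall $W'$ of size $s_{j-1}$ inside it with $Z(W')\ne Z(W)$, pass to~$W'$. This happens at most $\alpha$ times. We end with a wall $W$ of size $s_j$, where $j\ge1$, such that all subwalls $W'$ of size $s:=s_{j-1}$ inside $W$ have $Z(W')=Z(W)=:Z$.

A \emph{nest} is a sequence $W_0,\dots,W_{p+2}$ of subwalls of size at least $s$ inside~$W$, each inside the next. Its \emph{territory} is $K(W_{p+2})$. Every vertex of $Z$ has a neighbour in every territory. By the choice of~$s_j$, there are as many disjoint territories as we shall need.

If $|S|\le p+1$, the rows and columns of $W$ that avoid $S$ (as paths in~$G$) lie in one component $M(S)$ of $G-S$. This component contains every territory and every cycle $C(W_i)$ of a nest that avoids~$S$. Hence it also contains $Z\setminus S$. One of $C(W_1),\dots,C(W_{p+2})$ avoids~$S$, and all neighbours of $I(W_i)$ lie in $C(W_i)\cup Z$. This shows:
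\claim{c:local}{If $D\ne M(S)$ is a component of $G-S$ with a neighbour in $K(W_0)$, then $D\cup(N(D)\setminus Z)\subseteq I(W_i)$ for some $i$ with $C(W_i)\subseteq M(S)$.}
If $X$ meets two components of $G-S$, then each of them is adjacent to all of~$S$, as $X$ is inseparable. Applying (\ref{c:opt}) and~(\ref{c:local}) to an edge of $C(W_0)$, we see that $X$ meets every territory.

Suppose that $|Z|\ge p-3$. We build a wheel. Its rim sets are $2m$ territories placed side by side and linked along a row. Its shared hubs are $p-3$ vertices of~$Z$. The other two hub sets of each rack come from a row above and a row below the territories, with vertical paths leading to them. A path of the wall around the upper hub sets closes the rim. Every rim set meets~$X$, so $X$ leans on this wheel. This contradicts Lemma~\ref{lem:wheel}.

So $|Z|\le p-4$. Fix a nest for which $K(W_0)$ contains the territory of another nest, and hence a vertex $u\in X$. Put $X_0:=X\cap I(W_{p+2})$. We choose the nest so that at least $n_0$ disjoint territories avoid its own. Then $|X\setminus X_0|\ge n_0$.
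\claim{c:planar}{The graph $G[X_0]$ is drawn in $D(W)$ as a subgraph of~$G_0'$, and none of its edges lies in three of its triangles.}
Indeed, a vertex of $X_0$ outside $G_0$ would be separated from other vertices of $X$ by $Z$ and a small society. If an edge lay in three triangles, one of these would enclose a vertex of~$X_0$, and that triangle together with $Z$ would separate~$X$. In both cases the separator has fewer than $p$ vertices. This proves~(\ref{c:planar}).

By~(\ref{c:opt}), the vertex $u$ has at least $p$ neighbours in~$X$. They lie in $X_0\cup Z$, so one of them, $v$, lies in~$X_0$. By~(\ref{c:planar}), $u$ and $v$ have at most $p-2$ common neighbours in~$X$. Hence $\ex(X/uv)>\ex(X)$. Choose a minimal set $X'$ with $X\setminus X_0\subseteq X'\subseteq X/uv$ and $\ex(X')>\ex(X)$. By optimality, $X'$ is not inseparable in $G/uv$. So there is a set $S\supseteq\{u,v\}$ of $p+1$ vertices such that a component $D\ne M(S)$ of $G-S$ meets~$X'$. Both $D$ and $M(S)$ meet $X$, so both are adjacent to all of~$S$. Let $i$ be as in~(\ref{c:local}). Then $X'\cap D\subseteq X_0$, so $f_{X'}(D)>0$ by the choice of~$X'$.

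Put $n:=|X'\cap D|$ and $b:=p-|S\cap Z|\ge4$. Let $\rho$ be the number of edges of $G/uv$ inside $X'\setminus Z$ with an end in~$D$. Then $\rho>bn$. These edges lie in the planar graph $G[X_0]/uv$, and have at most $b$ ends outside~$D$. Clearly $n\ne1$. If $n=2$, the two vertices are adjacent and have $b$ common neighbours in $G[X_0]/uv$, contrary to~(\ref{c:planar}). So $n\ge3$. If $b\ge5$, Euler's formula gives the contradiction
\[
\rho\le\tbinom n2+2(n+b)-4\le bn\quad(n=3,4),\qquad \rho\le3(n+b)-6\le bn\quad(n\ge5).
\]
So $b=4$, and therefore $Z\subseteq S$. As $\rho>4n\ge3n+3$, our edges have exactly four ends outside~$D$. Each of these is linked to $C(W_i)$ by a path through $M(S)\cap K(W_i)$. Replace the parts of these paths inside vortices by edges of~$G_0'$. This shows that the graph formed by our $\rho$ edges stays planar if we add a vertex adjacent to the four ends. We can then also add a 4-cycle through them. Hence $\rho+8\le3(n+5)-6$, so $\rho\le3n+1\le bn$, a contradiction.
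\end{proof}

A \emph{strip} of \emph{length} $\ell$ for $(G,X)$ is an induced subgraph $H=H_1\cup\dots\cup H_\ell$ of $G$, together with disjoint sets $S_0,\dots,S_\ell$ of the same size $k\ge1$ and a set $Z$ of \emph{apices} outside~$H$, such that:
\begin{itemize}
\item each \emph{bag} $H_i$ is connected and induced, and contains $S_{i-1}\cup S_i$ and a further vertex that lies in~$X$;
\item $V(H_i\cap H_{i+1})=S_i$, and other pairs of bags are disjoint;
\item all neighbours of $V(H)\setminus(S_0\cup S_\ell)$ outside $H$ are apices, and every apex has a neighbour in every bag;
\item $H$ contains $k$ disjoint $S_0$--$S_\ell$ paths.
\end{itemize}
We fix such paths, and use them to number the vertices of each $S_i$ by $1,\dots,k$.

Consider any linkage from $S_{i-1}$ to $S_j$ in $H_i\cup\dots\cup H_j$, and number its tracks by their first vertices. An apex is \emph{joined} to a track if it has a neighbour on that track or in a bridge adjacent to it. The \emph{pattern} of the linkage records the permutation of $\{1,\dots,k\}$ it induces, which tracks are joined to which tracks and apices, and which pairs of tracks are crossed. The strip is \emph{homogeneous} if the set of patterns of such linkages is the same for all $i\le j$.

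\begin{lem}\label{lem:strip}
For all $w$ and $\ell$, every candidate $(G,X)$ with tree-width less than $w$ and $|X|$ large enough has a homogeneous strip of length $\ell$ with $k\le w$.
\end{lem}

\begin{proof}
Let $|S|\le w$. If $X$ meets several components of $G-S$, then each of these has at least $p+1$ neighbours. As $K_{p+1,p+1}$ has a $K_{p+2}$ minor, $X$ meets at most $c:=p2^w$ components of $G-S$.

Fix a tree-decomposition of width less than~$w$. If $D$ is a component left after deleting a part, then the nearest part that meets $D$ contains $N(D)$. Delete that part, and pass to a component $D'\subsetneq D$ with most vertices in~$X$. Then $|X\cap D'|\ge(|X\cap D|-w)/c$. We iterate this until no vertex of $X$ is left, and thin out the resulting sequence. We obtain an arbitrarily long chain of nested separations of order at most $w$, with a vertex of $X$ strictly between any two consecutive separators.

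Split this chain into long stretches. If within every stretch there lies a separation of smaller order, we can take one from every other stretch, and get a long chain of the same kind with a smaller bound on the order. After at most $w$ repetitions we have a long chain $(A_i,B_i)$ of separations of equal order, with no separation of smaller order between them. By Menger's theorem, their separators are linked by disjoint paths.

By Ramsey's theorem we may assume that each of these paths is trivial or meets the separators in distinct vertices. Let $Z_0$ be the set of vertices of the trivial paths. For $i<j$, consider the components of $G[B_i\cap A_j]-Z_0$ that meet a path. Record which paths each of them meets, its neighbours in $Z_0$, its set of patterns, and whether it has a vertex of $X$ outside the two separators. By Ramsey's theorem again, we may assume that this record is the same for all $i<j$.

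The components that meet no path are components of $G-Z_0$, so at most $c$ of them meet~$X$. Hence one of the recorded components has a vertex of $X$ outside the separators. Its copies for $j=i+1$ are the bags of the desired strip.
\end{proof}

\section{Routing through a Strip}
\label{sec:routing}

Let $X$ be inseparable, and let $H$ be a homogeneous strip for $(G,X)$. Since linkages in consecutive bags can be concatenated, the permutations occurring in patterns form a group~$\Pi$. For the same reason, the relations `joined in some pattern' and `crossed in some pattern' are invariant under~$\Pi$.

Call $i$ and $j$ equivalent if $i=j$ or the transposition $(ij)$ lies in~$\Pi$. Crossed tracks have equivalent numbers. Keep the equivalence classes that contain a pair crossed in some pattern, and split the others into singletons. The resulting sets are the \emph{classes} of the strip. A track whose number lies in a class $Q$ is a \emph{$Q$-track}.

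For a class $Q$, let $Y(Q)$ be the set of apices and of numbers outside $Q$ that are joined to a member of $Q$ in some pattern. The group $\Pi$ contains all permutations of~$Q$. Hence every member of $Q$ is joined to every other member of $Q\cup Y(Q)$ in some pattern, and any two members of $Q$ are crossed in some pattern. The \emph{value} of $Q$ is
\[
2|Q|+|Y(Q)|.
\]

\begin{lem}\label{lem:nomix}
Let $Q$ be a class and $g\notin Q$. If two linkages of $H$ differ only in the tracks numbered by $Q\cup\{g\}$, then their tracks numbered $g$ have the same last vertex.
\end{lem}

\begin{proof}
Otherwise $\Pi$ contains a permutation $\sigma$ of $Q\cup\{g\}$ with $\sigma(i)=g$ for some $i\in Q$. If $Q$ has a second member~$j$, then conjugating $(ij)$ by $\sigma$ shows that $g$ is equivalent to $\sigma(j)\in Q$. If $Q=\{i\}$, then $i$ and $g$ are crossed in some pattern, by Lemma~\ref{lem:cross}. Both conclusions contradict $g\notin Q$.
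\end{proof}

The \emph{middle} of the strip is the union $H^*$ of all its bags except the first and the last $2p+4$. Let $L$ and $R$ be the first and the last of the sets $S_i$ in~$H^*$.

\begin{lem}\label{lem:return}
Let $Q$ be any set of $q$ track numbers, and $Y$ a set of $y$ other numbers and apices. Obtain $G'$ from $G$ by deleting $V(H^*)\setminus(L\cup R)$ and the apices in~$Y$, and adding an edge between the vertices numbered $i$ in $L$ and $R$ for every $i\notin Q\cup Y$. Then $G'$ has $\min\{q,\,p+1-q-y\}$ disjoint paths from the vertices of $L$ with numbers in $Q$ to the vertices of $R$ with numbers in~$Q$.
\end{lem}

\begin{proof}
Otherwise a smaller set $S$ separates these vertices in~$G'$. Choose bags $H_a$ before and $H_b$ after the middle that avoid~$S$. One of the fixed paths with a number in $Q$ avoids~$S$, so $H_a$ and $H_b$ lie in different components of $G'-S$. Hence $S$ contains every apex outside~$Y$. It also contains a vertex between $H_a$ and $H_b$ of each fixed path whose number is not in $Q\cup Y$. Therefore
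\[
S':=\big(S\setminus V(H_a\cup\dots\cup H_b)\big)\cup Z\cup S_a
\]
has at most $|S|+q+y\le p$ vertices. An $H_a$--$H_b$ path in $G-S'$ has no inner vertex in the bags between these two, so it lies in $G'-S$. Thus no such path exists. So $S'$ separates two vertices of~$X$, a contradiction.
\end{proof}

We call these paths \emph{return paths}. Given any linkage of $H^*$ that induces the identity, we can realize them in $G$ by replacing the added edges with tracks.

\begin{lem}\label{lem:route}
If $X$ is heavy, the strip is long enough in terms of $p$, and some class has value at least $p+1$, then $G$ has a $K_{p+2}$ minor.
\end{lem}

\begin{proof}
Let $Q$ be such a class, and put $Y:=Y(Q)$, $q:=|Q|$ and $y:=|Y|$. We build a linkage of $H^*$ from left to right, in steps. In one step we can permute the $Q$-tracks arbitrarily, join a $Q$-track to another member of $Q\cup Y$, or cross two $Q$-tracks. For the last two we use one bag with a suitable pattern, and a second bag to undo its permutation. Before, between and after the steps we follow the fixed paths through at least one bag.

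Suppose first that $q+y\ge p$. Pick $a\in Q$ and a set $Y'$ of $p-1$ other members of $Q\cup Y$. Join $a$ to every member of $Y'$, and do this $2m$ times. Cut the track $a$ accordingly into $2m$ rim sets, to which we add the interiors of the joining paths. The apices in $Y'$ are shared hubs. Each track in $Y'$, without its ends, is cut into two hub sets. By Lemma~\ref{lem:return}, applied to $\{a\}$ and $Y'$, a return path closes the rim, so we have a wheel. Any set of fewer than $p$ vertices avoids some rim set together with a bag that meets it, and this bag meets~$X$. So $X$ leans on the wheel, and Lemma~\ref{lem:wheel} applies.

Now let $h:=p-q-y\ge1$. As $2q+y\ge p+1$, we have $h\le q-1$. Lemma~\ref{lem:return} provides $h$ return paths. The apices in~$Y$, and the tracks in $Y$ without their ends, will be $y$ of our branch sets. The others are made from \emph{tokens} travelling along the $Q$-tracks, each of which collects the vertices it passes. The tokens form a queue
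\[
c_1,\dots,c_h,\ u_1,\dots,u_{q+2},\ c'_1,\dots,c'_h.
\]
The token $c_j$ starts at the end in $L$ of the $j$th return path. Since $h<q$, one $Q$-track is empty at first. We use disjoint segments of it to make the $y$ branch sets from $Y$ pairwise adjacent. Then we start $u_1,\dots,u_{q-h}$ on the empty tracks.

From now on $q$ tokens are present at any time. We join them to each other and to all members of~$Y$. Then we stop the oldest token, start the next token of the queue on the next vertex of its track, and repeat. There is one exception. When $u_1,\dots,u_q$ are present, we cross the tracks of $u_1$ and $u_2$, and there replace both at once by $u_{q+1}$ and $u_{q+2}$. The cross makes each of $u_1,u_2$ adjacent to each of $u_{q+1},u_{q+2}$. When the queue is exhausted and the last tokens have been joined, we permute the $Q$-tracks so that $c_j'$ arrives at the end in $R$ of the $j$th return path. All other tracks keep their numbers, so the return paths can be realized in~$G$.

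Any two tokens at distance at most $q$ in the queue are now adjacent, and so are $u_1$ and $u_{q+2}$. Merge $c_j$, the $j$th return path and $c_j'$ into one branch set. It is adjacent to $u_i$ through $c_j$ if $i\le j+1$, because $h\le q-1$, and through $c_j'$ if $i\ge j+2$. We have found $y+h+(q+2)=p+2$ pairwise adjacent branch sets.
\end{proof}

\section{Counting the Edges of a Strip}
\label{sec:count}

The following lemma is the core of the proof.

\begin{lem}\label{lem:count}
Let $X$ be inseparable, and let $H$ be a homogeneous strip of length $\ell>4kp$ all of whose classes have value at most~$p$. Then $f_X\big(V(H)\setminus(S_0\cup S_\ell)\big)<0$.
\end{lem}

\begin{proof}
All linkages in this proof run from $S_0$ to $S_\ell$. When a class $Q$ is under discussion, we write $q:=|Q|$ and $y:=|Y(Q)|$. Note that a connected subset of $V(H_i)\setminus(S_{i-1}\cup S_i)$ that meets $X$ has at least $p+1$ neighbours in~$G$.

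We begin by choosing a linkage. Given a linkage and a class $Q$, let $U_Q$ be the set of vertices that lie on a track outside $Q$ in some linkage with the same $Q$-tracks. This set depends only on the $Q$-tracks. Treat the classes one after another. For each class $Q$, reroute the $Q$-tracks, keeping the other tracks, so that $U_Q$ becomes as large as possible.

Consider the moment just after $Q$ has been treated. Put $J:=H-U_Q$. Each $S_i$ meets $J$ in $q$ vertices, and defines a separation of $J$ of order~$q$. Extend these separations to a maximal chain of separations of order $q$ between $S_0\cap V(J)$ and $S_\ell\cap V(J)$. The vertices in their separators lie on the $Q$-tracks, and we call them \emph{tight}.

Let $S$ and $S'$ be the separators of two consecutive separations, and let $I$ be the set of vertices of $J$ strictly between them. We show:
\claim{c:cell}{If $S\ne S'$, then $I$ avoids $X$.}
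Put $L':=S\setminus S'$, $R':=S'\setminus S$ and $r:=|L'|$. As the chain is maximal, every component of $J[I]$ has neighbours in both $L'$ and~$R'$. For the same reason, $L'$ and $R'$ are the only $L'$--$R'$ separators of size at most $r$ in $J':=J[I\cup L'\cup R']$.

Suppose that $I$ meets $X$, and let $N:=N(I)\cap U_Q$. Assume first that $H[U_Q]$ has $|N|$ disjoint paths from $N$ to the tracks outside~$Q$, ending on distinct tracks. All these tracks lie in $Y(Q)$, and so do the apices adjacent to~$I$. Then $|N(I)|\le2q+y\le p$, which is impossible. So either two of $|N|$ such paths end on the same track, or Lemma~\ref{lem:two} applies in $H[U_Q]$. In both cases we get a linkage with the same $Q$-tracks, and two disjoint paths in $H[U_Q]$ from vertices $b_1,b_2\in N$ to this linkage that end on the same track~$g$, in this order.

Add $b_1$ and $b_2$ to $J'$, with their edges to~$I$. A set of at most $r$ vertices separating $L'\cup\{b_1\}$ from $R'\cup\{b_2\}$ in this graph must be $L'$ or~$R'$. Neither of these does so. Hence there are $r+1$ disjoint paths between the two sets, and we can reroute $g$ and the $Q$-tracks along them. By Lemma~\ref{lem:nomix}, the path from $b_1$ ends at~$b_2$. So the new $Q$-tracks lie in $J$, and the new track $g$ meets~$I$. For these $Q$-tracks, $U_Q$ is strictly larger. This contradiction proves~(\ref{c:cell}).

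Let $\P$ be the linkage obtained when all classes have been treated. From now on, tracks and bridges are those of~$\P$. The $Q$-tracks and $U_Q$ have not changed since $Q$ was treated. If $S=S'$, then $I$ avoids the $Q$-tracks and has at most one neighbour on each. So~(\ref{c:cell}) implies the following.
\claim{c:star}{Every vertex of $X$ on a track is tight. If a connected subset of a bridge meets $X$ and has two neighbours on some $Q$-track, then it meets~$U_Q$.}

Put $X_H:=X\cap V(H)$. Let $E$ be the set of edges with one end in $X_H$ and the other in $X_H\cup Z$. We shall charge some of these edges to the vertices of $X$ on the tracks, and count the others afterwards.

Order the tight vertices on the $Q$-tracks by their first appearance in a separator of the chain. A vertex that first appears in $S'$ has all its earlier neighbours in $S\cup S'$. So we can charge the edges of $E$ with both ends on $Q$-tracks to their ends, with at most $2q-1$ for each vertex.

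Fix a linear order of the classes, and call tracks \emph{higher} or \emph{lower} accordingly. A vertex $u$ of a bridge is \emph{tied} to a track if two paths through the bridge, meeting only in~$u$, lead from $u$ to that track. Let $x\in X$ lie on a $Q$-track~$a$. We charge to $x$ its edges to~$Z$, and every edge $xu\in E$ of one of the following types.
\begin{enumerate}[(a)]
\item The vertex $u$ lies on a lower track, and is the last neighbour of $x$ on that track.
\item The vertex $u$ lies on a higher track, and has a neighbour on $a$ after~$x$.
\item The vertex $u$ lies in a bridge and has a neighbour on $a$ after~$x$, and this bridge has a neighbour on $a$ before~$x$.
\item The vertex $u$ lies in a bridge, has a neighbour on $a$ after~$x$, is not of type~(c), and is tied to a higher track.
\end{enumerate}
\claim{c:charge}{At most $y$ of these edges are charged to $x$.}
The apices adjacent to $x$ lie in $Y(Q)$. So it suffices to map the set $N$ of vertices $u$ of types (a)--(d) injectively to tracks in $Y(Q)$. By~(\ref{c:star}), $N\subseteq U_Q$.

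Consider any linkage with the same $Q$-tracks as $\P$, and two disjoint paths from $N$ to this linkage that end on the same track $g$ outside~$Q$. The one with the earlier end must start at a vertex of type~(a). Otherwise we could extend it to a vertex of $a$ after $x$, and extend the other path to~$x$, so that $a$ and $g$ would be crossed. Vertices of type~(a) lie on~$\P$. So by Lemma~\ref{lem:two}, applied in $H[U_Q]$, there are disjoint paths $P_u$ from all $u\in N$ to the tracks of $\P$ outside~$Q$.

Map a vertex of type~(d) to a higher track to which it is tied. Map every other $u\in N$ to the track on which $P_u$ ends. All these tracks are joined to~$a$. Suppose that $u$ and $u'$ are mapped to the same track~$g$.

If $u$ has type~(d), then $g$ is higher, so $u'$ does not have type~(a). Some path from $u'$ to $g$ avoids $u$ and the other tracks, and $u$ is tied to~$g$. By Menger's theorem there are two disjoint $\{u,u'\}$--$g$ paths avoiding the other tracks. We have just excluded this.

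So neither vertex has type~(d). Let $P_u$ end before $P_{u'}$. Then $u$ has type~(a), so $g$ is lower, and $u'$ must have type~(c). The bridge containing $u'$ links a vertex of $a$ before $x$ to a vertex of $g$ after~$u$. Together with the edge $xu$ this crosses $a$ and~$g$, a contradiction. This proves~(\ref{c:charge}).

Thus every vertex of $X$ on a track is charged at most $2q-1+y\le p-1$ edges. By (a) and~(b), every edge of $E$ between tracks of different classes has been charged. So each remaining edge of $E$ has an end $u$ in a bridge. If its other end $x$ lies on a track, then either $x$ is the last neighbour of $u$ on that track, or the edge is \emph{special}: the vertex $u$ has a later neighbour on the track, $x$ is the first neighbour of the bridge on it, and $u$ is tied to no higher track.

Let $B$ be a bridge and $\emptyset\ne M\subseteq X\cap B$. For $C\subseteq M$, let $\rho(C)$ be the number of uncharged edges of $E$ with one end in $C$ and the other in $M$, in $Z$, or on a track.
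\claim{c:bridge}{There is a non-empty set $C\subseteq M$ with $\rho(C)\le p|C|$. The inequality is strict if $C=M$ and no vertex of $M$ has a neighbour in $X$ on a track.}

Call a connected subset of $B$ that meets $M$ a \emph{piece}. We partition the neighbours of a piece into \emph{blocks}: the neighbours on one track form a block, and every other neighbour forms a block by itself. Let $d$ be the least number of blocks of a piece, and let $D$ be a minimal piece with $d$ blocks. The bridge $B$ is adjacent to some track. For every class $Q$ with a track adjacent to~$B$, all tracks and apices adjacent to $B$ lie in $Q\cup Y(Q)$, so
\begin{equation}\label{e:d}
d\le q+y\le p-q.
\end{equation}

As $|N(D)|\ge p+1$, some track contains two neighbours of~$D$. Let $a$ be a highest such track, and from now on let $Q$ be its class. Let $x_0$ be the first neighbour of $D$ on~$a$. For all pieces in $D$, refine the blocks by separating $x_0$ from the rest of~$a$. Then $D$ has $d+1$ blocks, and by the choice of $D$ every piece in $D$ has at least $d+1$. By Menger's theorem, every vertex of $M\cap D$ has a fan through $D$ to all $d+1$ blocks of~$D$. In particular, it is tied to~$a$.

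Let $D_1\subseteq D$ be a minimal piece with $d+1$ refined blocks, and put $C:=M\cap D_1$. The paths of such a fan from a vertex of $C$ leave $D_1$ through distinct blocks of $D_1$. So they use all these blocks, and do not return to~$D_1$.

As $d+1\le p<|N(D_1)|$, some block of $D_1$ has at least two vertices. Choose it on a track outside $Q$ if possible, and split it into its first vertex, forming $B_1$, and the rest, $B_2$. As before, the choice of $D_1$ implies that every vertex of $C$ has a fan through $D_1$ to all the $d+2$ blocks we now have. We shall find two further blocks $B_3,B_4$, neither of them an apex, such that no $B_1$--$B_4$ path through $D_1$ is disjoint from a $B_2$--$B_3$ path through~$D_1$.

Suppose first that $B_1\cup B_2$ lies on a track $g$ outside~$Q$. Take a fan from a vertex of $C$ to the blocks of~$D$. Let $B_3$ and $B_4$ be the blocks of $D_1$ through which it reaches $x_0$ and the rest of~$a$, respectively. Two disjoint paths as above would extend to show that $a$ and $g$ are crossed, which they are not.

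Suppose now that $B_1\cup B_2$ lies on a $Q$-track. Then all blocks of $D_1$ off the $Q$-tracks are single vertices. By~(\ref{c:star}), $D_1$ meets~$U_Q$. Apply Lemma~\ref{lem:onepass} in $H$ without the $Q$-tracks. We obtain a linkage with the same $Q$-tracks, in which exactly one track $g$ passes through~$D_1$. Let $B_3$ and $B_4$ consist of the vertices of $g$ just before and just after~$D_1$. Two disjoint paths as above would exchange the ends of $g$ and a $Q$-track, contrary to Lemma~\ref{lem:nomix}.

Consider the graph formed by $G[D_1]$ and its edges to $B_1,\dots,B_4$, with each $B_i$ identified to a vertex~$b_i$. Apply Theorem~\ref{thm:two}, and contract the edge $b_1b_2$. We get a planar graph on $C$ and a triangle. With $n:=|C|$, it has at most $3n$ edges with an end in~$C$. There are $d-2$ further blocks. So the number of edges inside $C$, plus the number of adjacent pairs of a vertex of $C$ and one of the $d+1$ blocks of~$D_1$, is at most $3n+(d-2)n=(d+1)n$.

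The edges counted in $\rho(C)$ that leave $C$ and are not special give distinct pairs. A special edge to $a$ ends at $x_0$, and gives a pair of its own. Now consider a special edge from $u\in C$ to another track. That track is not higher than $a$, since it contains two neighbours of~$D$. It is not lower, since $u$ is tied to~$a$. So it is a $Q$-track, and $u$ has at most $q-1$ such edges. By~(\ref{e:d}),
\[
\rho(C)\le(d+1)n+(q-1)n\le pn.
\]
In the situation of the second assertion of~(\ref{c:bridge}), only edges inside $C$ and edges to at most $d-2$ apices are counted. Then $\rho(C)<3n+(d-2)n\le pn$. This proves~(\ref{c:bridge}).

For each bridge $B$, start with $M=X\cap B$, and repeatedly remove a set $C$ as in~(\ref{c:bridge}). This counts every uncharged edge, at a cost of at most $p$ per vertex. Now consider any bag. If it has a vertex of $X$ on a track, that vertex costs at most $p-1$, and it lies in at most two bags. If not, some bridge inside this bag meets $X$, and the last inequality used for that bridge is strict. Hence $|E|\le p|X_H|-\ell/2$, and
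\[
f_X\big(V(H)\setminus(S_0\cup S_\ell)\big)\le|E|-p(|X_H|-2k)\le 2kp-\ell/2<0.\qedhere
\]
\end{proof}

\section{Proof of the Main Result}
\label{sec:main}

\begin{proof}[Proof of Theorems~\ref{thm:sets} and~\ref{thm:main}]
Suppose there are candidates $(G,X)$ with $|X|$ arbitrarily large. For each size $n$ of $X$ that occurs, let $c(n)$ be the largest value of $\ex(X)$. The integers $c(n)$ are bounded below. If they are also bounded above, choose $n_0\ge p$ so that $c(n)\le\limsup c$ for all $n\ge n_0$. Otherwise put $n_0:=p$. In both cases there are infinitely many $n$ such that $c(n)\ge c(n')$ for all occurring $n'$ with $n_0\le n'\le n$. So there are $n_0$-optimal candidates with $|X|$ arbitrarily large.

By Lemma~\ref{lem:tw}, these have tree-width less than some fixed~$w$. By Lemma~\ref{lem:strip}, one of them has a homogeneous strip with $k\le w$ whose length exceeds $4wp+n_0$ and suffices for Lemma~\ref{lem:route}. By that lemma, all its classes have value at most~$p$. Omit the last $n_0$ bags, which leaves at least $n_0$ vertices of $X$ outside the strip. Now Lemma~\ref{lem:count} contradicts~(\ref{c:opt}).

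This proves Theorem~\ref{thm:sets}. Theorem~\ref{thm:main} is the case $X=V(G)$.
\end{proof}

Because of the choice of $n_0$, the proof gives no explicit value for~$N$.

\section{The Case of Connectivity $t-2$}
\label{sec:last}

The connectivity in the conjecture of Seymour and Thomas cannot be lowered in general. For $t=8$, the graphs obtained by pasting copies of $K_{2,2,2,2,2}$ along 5-cliques are 5-connected, have no $K_8$ minor, and exceed~(\ref{mader}) by one edge~\cite{Jorgensen}. So only connectivity $t-2$ remains open.

Lemma~\ref{lem:wheel}, which is responsible for the exact additive constant, already works at that connectivity. The main obstacle lies between Lemmas~\ref{lem:route} and~\ref{lem:count}. If separators of size $p$ are allowed, then a class of value exactly $p$ may enclose dense parts of the graph, and~(\ref{c:cell}) can fail. For such a class, the construction in Lemma~\ref{lem:route} would need $q$ return paths. No track would then be left to make the members of $Y(Q)$ adjacent, and each returning token would miss one of the~$u_i$. The missing adjacencies would have to come from stronger rooted minors inside the dense parts. We have not been able to prove that these exist.

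\end{document}
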